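\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{statement}{Statement}
\newtheorem{definition}{Definition}
\def\E{\mathbf{E}}
\def\T{\mathbf{T}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\done{\hfill$\Box$\vspace{.1in}}
\title{Oscillation of the error terms\\ in the circle and divisor problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $d(n)$ be the number of divisors of $n$, and $r(n)$ the number of its
representations as a sum of two squares. We write $R$ for either of the
error terms
$$\Delta(x)=\sum_{1\le n\le x}d(n)-x\log x-(2\gamma-1)x,\qquad
P(x)=\sum_{0\le n\le x}r(n)-\pi x,$$
and $V(I,g)$ for the number of sign changes of a function $g$ on an
interval $I$. It is classical that
\begin{equation}\label{old}
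V([X,2X],R)\gg\sqrt X .
\end{equation}

The reason is a spectral gap. Put
$$\begin{array}{llll}
\alpha=4\pi,& a_n=d(n)n^{-3/4}/(\pi\sqrt2),&\beta_n=-\pi/4&
\mbox{if }R=\Delta,\\[3pt]
\alpha=2\pi,& a_n=r(n)n^{-3/4}/\pi,&\beta_n=-3\pi/4&\mbox{if }R=P,
\end{array}$$
and define $f(t)=x^{-1/4}R(x)$, where $t=\alpha\sqrt x$. Voronoi's formula
represents $f$, up to a small error, by the series
\begin{equation}\label{series}
\sum_{n\ge1}a_n\cos(t\sqrt n+\beta_n),
\end{equation}
which has no frequencies in $(-1,1)$. Eremenko and Novikov \cite{EN} showed
that such a gap forces a non-zero real function of moderate growth to change
sign with lower density at least $1/\pi$. In the variable $x$ this is the
order of magnitude (\ref{old}). The function $\cos t$ shows that the gap
alone can give nothing more.

The bound (\ref{old}) goes back to Tong's paper of 1955 \cite{Tong}, and we
are not aware of any later improvement of its order. We settle the problem
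of whether this order is the true one.
\begin{statement}\label{st}
In both the circle and the divisor problem,
$$V([X,2X],R)/\sqrt X\to\infty,\quad X\to\infty.$$
\end{statement}
We prove this with a rate, at every level, and in short intervals.
\begin{theorem}\label{t1}
There is an absolute constant $c>0$ with the following property. If
$v\in\R$, $X\ge X_0(v)$ and $(\log X)^6\le U\le\sqrt X$, then
$R(x)-vx^{1/4}$ has at least $U(\log U)^c$ sign changes on
$[X,X+U\sqrt X]$. In particular,
$$V([X,2X],R)\gg\sqrt X(\log X)^c.$$
\end{theorem}
All jumps of $R$ are upward, so every second sign change gives a root of the
equation $R(x)=vx^{1/4}$.

The proof requires the distribution of values of $f$ on a much finer scale
than has been available. The letter $q$ will always denote a squarefree
positive integer. Writing $n=qm^2$ in (\ref{series}), one arrives at the
following model, due to Heath-Brown \cite{HB}.
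\begin{definition}
Let $\theta_q$ be independent and uniformly distributed on
$\T=\R/2\pi\Z$. We put
$$g_q(\theta)=\sum_{m\ge1}a_{qm^2}\cos(m\theta+\beta_{qm^2}),\qquad
G=\sum_q g_q(\theta_q).$$
\end{definition}
The last series converges in $L^2$. Heath-Brown proved that $x^{-1/4}R(x)$
converges to $G$ in distribution. The best rate known, due to Lamzouri
\cite{Lam}, is a negative power of $\log\log X$. We obtain a negative power
of $\log X$.
\begin{theorem}\label{t2}
There is an absolute constant $c>0$ such that for large $X$, for
$(\log X)^6\le U\le\sqrt X$, and uniformly in $v\in\R$,
$$\frac{\mathrm{meas}\,\{x\in[X,X+U\sqrt X]:R(x)\le vx^{1/4}\}}{U\sqrt X}
=\Pr(G\le v)+O\left((\log U)^{-c}\right).$$
\end{theorem}
Both theorems are unconditional. For $U=\sqrt X$ they also hold for the error
term in the mean square of the Riemann zeta function.

Our constant $c$ is effective but small, and Theorem \ref{t1} is probably far
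from the truth. As $R$ has typical size $x^{1/4}$ and moves by steps of size
$x^{o(1)}$, one expects $X^{3/4+o(1)}$ sign changes. We do not answer the
following question: {\em is $V([X,2X],R)\gg X^{1/2+\delta}$ for some
$\delta>0$?}

Section 2 surveys earlier work and describes the method. Section 3 collects
facts about the series (\ref{series}) and its model. In section 4 we replace
averages over $t$ by averages over a subtorus, and in section 5 we estimate
means of products on such a subtorus. Theorem \ref{t2} follows in section 6.
Theorem \ref{t1} is obtained by heating in sections 7 and 8, and section 9
deals with the zeta function.

\section{History and related results}

Tong \cite{Tong} proved: {\em there are $c_1,c_2>0$ such that $\Delta$ takes
every value of modulus at most $c_1X^{1/4}$ on $[X,X+c_2\sqrt X]$.}
Steinig \cite{Steinig} obtained bounds like (\ref{old}) for a class of error
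terms which contains $\Delta$ and $P$. Heath-Brown and Tsang \cite{HBT}
showed that Tong's interval is almost as short as possible: {\em there are
$\gg\sqrt X(\log X)^5$ disjoint subintervals of $[X,2X]$, of length
$\gg\sqrt X(\log X)^{-5}$, on which $R$ keeps its sign.} This does not bound
the number of sign changes from above, because they may come in clusters.
For a numerical study of the analogous question for the zeta function see
\cite{IR}. The recent survey \cite{Zhai} describes the state of the subject.
It also reports the observation of Ivi\'c and Zhai that a positive answer to
the question at the end of the Introduction would bear on a problem of Tsang.

The limit law was studied in \cite{HB,BCDL}. For $R=\Delta$ and $U=\sqrt X$,
the error in Theorem \ref{t2} was bounded by $(\log\log X)^{-1/8+o(1)}$ by
Lau \cite{Lau}, and by $(\log\log X)^{-3/4+o(1)}$ by Lamzouri \cite{Lam}, who
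has similar results for $P$. The double logarithm has a Diophantine origin.
The known general lower bound for a non-zero integer combination of $k$
square roots is doubly exponential in $k$, so only about $\log\log X$ moments
of $f$ can be computed. We use the same Diophantine information and no more.

Two ideas enter our proofs.
\vspace{.1in}

1. From \cite{EN} we take the device of counting the sign changes of a
function by using it as the initial condition for the heat equation. It rests
on the principle of Sturm and P\'olya \cite{Sturm,Polya} that a temperature
acquires no new sign changes. In \cite{EN} the heated function is then
treated by means of its spectral gap. To get beyond the gap, we measure how
much of the $L^1$ norm is lost in heating. Positive and negative heat cancel
only at the sign changes, so if these are few at the start, little can be
lost. Lemma \ref{loss} is an integrated form of this remark, with a direct
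proof. On the other hand, the model loses a definite amount
(Lemma \ref{model}).

Comparison of $\int|f|$ with $|\int f|$ is an old way of detecting zeros; for
recent quantitative versions see \cite{BR,Ste,Jiang}. Those results give many
zeros when the low frequencies of $f$ are small. In (\ref{series}) they
dominate, and the loss is a small difference of two norms. This is why we
need the distribution so precisely.
\vspace{.1in}

2. We do not try to exclude long approximate relations between square roots.
Instead we treat them as exact, and this confines the phases $t\sqrt q$ to
cosets of an unknown subtorus. The step is a simple abelian case of the
factorization idea of Green and Tao \cite{GT}. On the subtorus, any
$k\asymp\log\log U$ coordinates are independent. In general such independence
determines the distribution of a sum only up to a negative power of $k$. We
show that for our sums the error is exponentially small in $k$, because the
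subtorus is a {\em connected group}. The proof combines van der Corput's
differencing with the Brunn--Minkowski inequality.

\section{Application of Voronoi's formula}

We use the truncated formula
\begin{equation}\label{vor}
x^{-1/4}R(x)=\sum_{n\le y}a_n\cos(\alpha\sqrt{nx}+\beta_n)
+O_\epsilon(x^{1/4+\epsilon}y^{-1/2}),\quad1\le y\le x,
\end{equation}
see \cite[Ch. 3 and 13]{Ivic}. The coefficients satisfy
$a_n\ll d(n)n^{-3/4}\ll n^{-0.74}$, and $a_p\asymp p^{-3/4}$ for primes
$p\equiv1\pmod4$. The functions $d$ and $r/4$ are multiplicative, and
inspection of prime powers gives $a_{qm^2}\le a_qd(m^2)m^{-3/2}$. Thus
\begin{equation}\label{C0}
\sum_{m\ge1}a_{qm^2}\le C_0a_q
\end{equation}
with an absolute constant $C_0\ge1$. The values of the phases $\beta_n$ will
play no role.

From now on $T$ is large, and
$$I=[T,T+H],\quad(\log T)^5\le H\le T,\quad
M=\lfloor(\log H)^{1/3}\rfloor,\quad k=\lfloor\log M/\log 2\rfloor.$$
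The mean value of a function $u$ over $I$ is denoted by $\langle u\rangle$.
Let $N\le M$ be the number of squarefree $q\le M$. We index the coordinates
of $\T^N$ by these $q$, and put $\omega=(\sqrt q)_{q\le M}$.

Convolution with the heat kernel
$$K_s(y)=(4\pi s)^{-1/2}e^{-y^2/(4s)}$$
multiplies the $n$-th term of (\ref{series}) by $e^{-sn}$. Accordingly, for
$s\ge0$ we define $g_{q,s}$ and $G_s$ by replacing $a_n$ with $e^{-sn}a_n$ in
Definition 1. A superscript $M$ means that only the terms with $n=qm^2\le M$
are kept. So $G_s^M$ is a function on $\T^N$, and we put
$$f_s^M(t)=G_s^M(t\omega)=\sum_{n\le M}e^{-sn}a_n\cos(t\sqrt n+\beta_n).$$
For large $M$ we have
\begin{equation}\label{crude}
|G_s^M|\le M^{1/2},\qquad|\partial G_s^M/\partial\theta_q|\le M.
\end{equation}

\begin{lemma}\label{trunc}
Uniformly in $s\ge0$, the quantities $\langle(f_s^M)^2\rangle$ and
$\E G_s^2$ are bounded, and
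$$\langle(f-f_0^M)^2\rangle\ll M^{-2/5},\qquad\E(G_s-G_s^M)^2\ll M^{-2/5}.$$
\end{lemma}

{\em Proof}. The assertions about $G_s$ follow from orthogonality, as
$\sum_{n>M}a_n^2\ll M^{-2/5}$. The mean value theorem of Montgomery and
Vaughan \cite{MV} gives
$$\Big\langle\Big|\sum c_ne^{it\sqrt n}\Big|^2\Big\rangle\ll
\sum|c_n|^2(1+\sqrt n/H)$$
for every finite sum. This bounds $\langle(f_s^M)^2\rangle$. Using
(\ref{vor}) with $y=T^{3/2}$, and $\sum_{n\le y}d(n)^2/n\ll(\log y)^4$, we
also get
$$\langle(f-f_0^M)^2\rangle\ll M^{-2/5}+(\log T)^4/H+T^{-2/5}.$$
The last two terms are at most $H^{-1/5}$.\done

We record two elementary inequalities. If $w$ is a real random variable with
$\E w=0$ and $|w|\le1$, and $w'$ is an independent copy, then
\begin{equation}\label{var}
1-|\E e^{iw}|^2=\E(1-\cos(w-w'))\ge\tfrac14\E(w-w')^2=\tfrac12\E w^2.
\end{equation}
If $w_q$ are real, have mean zero, and any four of them are independent, then
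\begin{equation}\label{four}
\E\Big(\sum w_q\Big)^4\le3\Big(\sum\sup|w_q|^2\Big)^2.
\end{equation}
The next lemma is essentially known \cite{HB,BCDL}; we need the uniformity.
\begin{lemma}\label{dens}
If a set $\mathcal Q$ of squarefree numbers contains all primes
$p\equiv5\pmod8$, then
$$\Big|\E\exp\Big(i\xi\sum_{q\in\mathcal Q}g_q(\theta_q)\Big)\Big|\ll
\exp(-|\xi|^{5/4}),\quad\xi\in\R,$$
with an absolute constant. The density of $G$ is bounded, continuous and
everywhere positive.
\end{lemma}

{\em Proof}. Let $|\xi|$ be large. For primes $p\equiv5\pmod8$ with
$p\ge C|\xi|^{4/3}$, where $C$ is a large constant, (\ref{C0}) gives
$|\xi g_p|\le1$. So $|\E e^{i\xi g_p}|^2\le1-\xi^2a_p^2/4$ by (\ref{var}).
The sum of $\xi^2a_p^2$ over these primes is $\gg|\xi|^{4/3}/\log|\xi|$,
which proves the estimate.

It follows that $G$ and $G-g_1(\theta_1)$ have bounded real analytic
densities, say $\rho$ and $\rho_1$, and
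$\rho(x)=\E\rho_1(x-g_1(\theta_1))$. The zeros of $\rho_1$ are isolated, and
$g_1$ is continuous and non-constant. Hence $\rho(x)>0$.\done

We shall also need many coefficients of a prescribed size.
\begin{lemma}\label{count}
There is a constant $\eta>0$ such that for all large $\xi$
$$\#\{q:\eta\le\xi a_q\le1/(2C_0)\}\gg\sum_q\min(1,\xi^2a_q^2).$$
\end{lemma}

{\em Proof}. It is enough to find $\kappa>0$ such that for large $x$
\begin{equation}\label{reg}
\#\{q:a_q\ge x^{-3/4}\}\asymp x(\log x)^{\kappa-1}.
\end{equation}
Indeed, dyadic summation then bounds the sum in the lemma by
$O(\xi^{4/3}(\log\xi)^{\kappa-1})$. Subtracting the counts at
$x=(\xi/\eta)^{4/3}$ and $x=(2C_0\xi)^{4/3}$, with $\eta$ small, gives a
lower bound of the same order for the left side.

Let $\mathcal P$ be the set of odd primes and $\kappa=2^{4/3}$ if $R=\Delta$.
Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ and $\kappa=2^{1/3}$
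if $R=P$. In this proof $p\in\mathcal P$, and $m,n$ are products of distinct
primes from $\mathcal P$. Put $\nu(n)=\prod_{p|n}(2^{-4/3}p)$; each factor
exceeds $1$. We have $a_q\ne0$ exactly when $q$ is of the form $n$ or $2n$,
and then $a_q\asymp\nu(n)^{-3/4}$. So it suffices to show that
$A(x)=\#\{n:\nu(n)\le x\}$ has the order stated in (\ref{reg}).

We follow Chebyshev's method. Standard estimates for primes give
$$\vartheta(x):=\sum_{\nu(p)\le x}\log\nu(p)\sim\kappa x,\qquad
\prod_{\nu(p)\le x}\Big(1+\frac1{\nu(p)}\Big)\asymp(\log x)^\kappa.$$
Hence $\Lambda(x):=\sum_{\nu(n)\le x}1/\nu(n)\ll(\log x)^\kappa$. For the
opposite bound, give the numbers $n$ composed of primes with $\nu(p)\le z$
probabilities proportional to $1/\nu(n)$. The mean of $\log\nu(n)$ is at most
$\sum_{\nu(p)\le z}\log\nu(p)/\nu(p)\le C\log z$. If $z=x^{1/(2C)}$, then
$\nu(n)\le x$ with probability at least $1/2$. Thus
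$\Lambda(x)\asymp(\log x)^\kappa$. Now
$$\sum_{\nu(n)\le x}\log\nu(n)=\sum_{\nu(m)\le x}\;
\sum_{p\nmid m,\ \nu(p)\le x/\nu(m)}\log\nu(p).$$
The inner sum is non-negative and lies between
$\vartheta(x/\nu(m))-\log\nu(m)$ and $\vartheta(x/\nu(m))$. Since
$0\le\log x-\log\nu(n)\le x/\nu(n)$ for $\nu(n)\le x$, we obtain
$x\Lambda(\sqrt x)\ll A(x)\log x\ll x\Lambda(x)$.\done

\section{Reduction to a subtorus}

Let $L\subset\R^N$ be a subspace spanned by integer vectors. The image $S$ of
$L^\perp$ in $\T^N$ is a closed connected subgroup, which we call a
{\em subtorus}. We write $\E_{\theta+S}$ for the mean over a coset with
respect to Haar measure. The mean over $S$ of a character
$e^{il\cdot\theta}$, $l\in\Z^N$, is $1$ if $l\in L$ and $0$ otherwise.
\begin{definition}
The subtorus $S$ is called $k$-free if every non-zero vector of $L$ has more
than $k$ non-zero coordinates.
\end{definition}
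Equivalently, the coordinate projection $L^\perp\to\R^J$ is surjective for
every set $J$ of at most $k$ indices. In this case any $k$ coordinates of a
random point of a coset of $S$ are independent and uniformly distributed.
The whole torus is $k$-free.

\begin{proposition}\label{sub}
There is a $k$-free subtorus $S\subset\T^N$ such that
$$\langle\Phi(t\omega)\rangle=\langle\E_{t\omega+S}\Phi\rangle+O(1/M)$$
for every function $\Phi$ on $\T^N$ whose modulus and first partial
derivatives are bounded by $M^5$.
\end{proposition}

{\em Proof}. Let $|l|$ denote the maximum norm. Put
$$K=M^8,\qquad B=M^{9M},\qquad\delta_j=H^{-1/2}B^{10j}.$$
Notice that $N!\,K^N\le B$. Let $L_j$ be the real span of the vectors
$l\in\Z^N$ with $|l|\le K$ and $|l\cdot\omega|\le\delta_j$. These spaces
increase, so $L_j=L_{j+1}$ for some $j$ with $0\le j\le N$. We call this
space $L$, and let $S$ be the corresponding subtorus. Choose a basis
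$l_1,\dots,l_m$ of $L$ among the vectors which define $L_j$. By Cramer's
rule, the coordinates of any $l\in L$ in this basis are at most
$m!\,K^{m-1}|l|$ in modulus. Therefore
\begin{equation}\label{small}
|l\cdot\omega|\le B|l|\delta_j,\quad l\in L.
\end{equation}

Suppose that a non-zero vector $l=\sum c_il_i$ vanishes outside a set $J$ of
at most $k$ indices. This condition is a homogeneous linear system for the
$c_i$, with integer coefficients bounded by $K$. Having a non-trivial
solution, it has one in integers $|c_i|\le B$, again by Cramer's rule. So we
may assume that $l\in\Z^N$ and $|l|\le B^2$. The numbers $\sqrt q$ are
linearly independent over the rationals \cite{Bes}, so $l\cdot\omega$ is a
non-zero algebraic integer. It has at most $2^k\le M$ conjugates, each of
modulus at most $B^3$. Together with (\ref{small}) this gives
$$B^{-3M}\le|l\cdot\omega|\le H^{-1/2}B^{10M+3}.$$
Then $\log H\ll M^2\log M$, contrary to $\log H\ge M^3$. Thus $S$ is
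$k$-free.

Replace $\Phi$ by its Fej\'er mean of degree $K$ in each variable. The
uniform error is $O(NM^5K^{-1}\log K)=O(1/M)$. The new function is bounded by
$M^5$, and the moduli of its Fourier coefficients have sum at most
$(2K+1)^NM^5\le B$.

Put $\tau=B^{-5}/\delta_j\le H^{1/2}$, and let $l\in\Z^N$, $|l|\le K$. If
$l\in L$, then $\tau|l\cdot\omega|\le B^{-3}$ by (\ref{small}). If
$l\notin L=L_{j+1}$, then $\tau|l\cdot\omega|\ge B^5$. In both cases the mean
of $e^{iul\cdot\omega}$ over $0\le u\le\tau$ differs from the mean of
$e^{il\cdot\theta}$ over $S$ by at most $B^{-3}$. Hence
$$\Big|\frac1\tau\int_0^\tau\Phi(\theta+u\omega)\,du-\E_{\theta+S}\Phi\Big|
\le B^{-2},\quad\theta\in\T^N.$$
We put $\theta=t\omega$ and average over $I$. It remains to notice that
$\langle\Phi((t+u)\omega)\rangle$ differs from $\langle\Phi(t\omega)\rangle$
by $O(M^5H^{-1/2})$ for $0\le u\le\tau$.\done

\section{Products on a subtorus}

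We begin with products of small total variance. The following lemma and its
proof by symmetric polynomials are adapted from work on pseudorandom
generators \cite{GY,GKM}.
\begin{lemma}\label{prod}
Let $Y_1,\dots,Y_N$ be complex random variables of modulus $1$, any $k$ of
which are independent, and let $\mu_j=\E Y_j$. If
$$W:=\sum_j(1-|\mu_j|^2)\le10^{-4}k,$$
then $\E\prod Y_j=\prod\mu_j+O(e^{-k/4000})$.
\end{lemma}

{\em Proof}. We may assume that $k$ is large. Put $m=\lfloor k/2\rfloor$ and
$J=\{j:|\mu_j|^2<1/2\}$, so that $|J|\le2W\le m/20$. For $j\notin J$ let
$Z_j=Y_j/\mu_j-1$. Then
$$\E Z_j=0,\quad|Z_j|\le3,\quad\E|Z_j|^2=|\mu_j|^{-2}-1,\quad
\sum\E|Z_j|^2\le2W.$$
Define $e_n$ by $\prod_{j\notin J}(1+zZ_j)=\sum e_nz^n$, and put
$Q=\prod_{j\in J}Y_j\prod_{j\notin J}\mu_j$. We compare
$$\Pi=\prod_jY_j=Q\sum_{n\ge0}e_n\quad\mbox{with}\quad
\Pi_m=Q\sum_{n=0}^me_n.$$
Each monomial of $\Pi_m$ involves at most $k$ variables, so
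$\E\Pi_m=\prod\mu_j$. The monomials of $e_0,\dots,e_m$ are pairwise
orthogonal, and $|Q|\le1$ is constant. Hence
$$\E|\Pi_m|^2\le|Q|^2\prod_{j\notin J}(1+\E|Z_j|^2)=1.$$

Let $\Omega$ be the event that $|\sum Z_j|>m/10$ or $\sum|Z_j|^2>m/10$.
Outside $\Omega$, the inequality $|1+w|\le\exp(\Re w+|w|^2/2)$ gives
$|\prod(1+zZ_j)|\le e^{2m/5}$ for $|z|=2$. By Cauchy's estimates,
$|\Pi-\Pi_m|\le2^{-m}e^{2m/5}\le e^{-m/4}$ there. Consequently
\begin{equation}\label{bad}
|\E\Pi-\E\Pi_m|\le e^{-m/4}+2\Pr(\Omega)^{1/2}.
\end{equation}

Let $(w_j)$ be one of the three families
$$\Re Z_j/9,\qquad\Im Z_j/9,\qquad(|Z_j|^2-\E|Z_j|^2)/9.$$
In each case $\E w_j=0$, $|w_j|\le1$ and $\sum\E w_j^2\le W$. On $\Omega$ we
have $|\sum w_j|\ge m/180$ for at least one family. Let $n$ be the largest
even integer not exceeding $m/500$. The $n$-th moment of $\sum w_j$ is the
same as for fully independent variables, and for those the inequality
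$e^x\le1+x+x^2$, $|x|\le1$, gives
$$\E\Big(\sum w_j\Big)^n\le n!\,\E\cosh\Big(\sum w_j\Big)\le n^ne^W.$$
So $\Pr(\Omega)\le3e^W(180n/m)^n\le3e^{W-n}\ll e^{-k/2000}$, and (\ref{bad})
proves the lemma.\done

When the total variance is large, limited independence is not enough, and we
use the group structure. For a continuous function $\phi$ of modulus $1$ on
$\T$, put
$$\chi(\phi,y)=1-\Big|\frac1{2\pi}\int_\T
\phi(\theta+y)\overline{\phi(\theta)}\,d\theta\Big|^2,\quad y\in\R.$$
If $\Psi_y(\theta,\theta')=\phi(\theta+y)\overline{\phi(\theta'+y)}$, then
\begin{equation}\label{hilb}
2\chi(\phi,y-y')=\|\Psi_y-\Psi_{y'}\|^2,
\end{equation}
the norm being that of $L^2(\T^2)$ with normalized measure.

\begin{proposition}\label{bm}
Let $S\subset\T^N$ be a $k$-free subtorus, and
$\Phi(\theta)=\prod_q\phi_q(\theta_q)$, where the $\phi_q$ are continuous and
of modulus $1$. Let $0<\delta<1$, and suppose that there is a set $J$ of $m$
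indices, $1\le m\le k$, such that
\begin{equation}\label{nondeg}
\chi(\phi_q,y)\ge\delta\quad\mbox{for}\quad q\in J,\quad1/2\le|y|\le2.
\end{equation}
Then the mean of $\Phi$ over every coset of $S$ is
$O(\exp(-10^{-7}\delta m))$.
\end{proposition}
Some assumption like (\ref{nondeg}) is necessary, because $\Phi$ could be a
character which is constant on $S$.

{\em Proof}. As $S$ is $k$-free, there is a linear map
$\ell:\R^J\to L^\perp$ with $(\ell y)_q=y_q$ for $q\in J$. Define
$$D(y)=\Big(\sum_{q\le M}\chi(\phi_q,(\ell y)_q)\Big)^{1/2},
\quad y\in\R^J.$$
This function is continuous and even, $D(0)=0$, and
$D(y+y')\le D(y)+D(y')$ by (\ref{hilb}). We have no control over the
coordinates of $\ell y$ outside $J$, and none is needed. Put
$\lambda=(10^{-5}\delta m)^{1/2}$ and
$$A=\{y\in[-1,1]^J:D(y)\le\lambda\},\qquad
A'=\{y\in[-2,2]^J:D(y)\le\lambda/2\}.$$
These sets are compact neighborhoods of the origin. We claim that their
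volumes satisfy
\begin{equation}\label{growth}
|A'|\le2^{-m/2}|A|.
\end{equation}

By (\ref{nondeg}), a point of $A'$ has at most
$\lambda^2/(4\delta)\le m/100$ coordinates of modulus at least $1/2$. So $A'$
is covered by the closed unit cubes centered at those points of
$\{0,\pm1,\pm2\}^J$ which have at most $m/100$ non-zero coordinates. Giving
each non-zero coordinate the weight $1/16$, we see that the number of these
points is at most
$$16^{m/100}(1+4/16)^m\le2^{m/2}.$$
Hence one of the cubes meets $A'$ in a compact set $A''$ with
$|A''|\ge2^{-m/2}|A'|$. The difference set $A''-A''$ is contained in $A$, and
the Brunn--Minkowski inequality gives $|A''-A''|\ge2^m|A''|$. This proves
(\ref{growth}).

Now let $\theta$ be a random point of the coset, and let $y,y'$ be uniformly
distributed in $A$, all three being independent. Translation by $\ell y$
preserves the distribution of $\theta$. So by the Cauchy--Schwarz inequality
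\begin{equation}\label{vdc}
|\E_\theta\Phi(\theta)|^2\le\E_\theta|\E_y\Phi(\theta+\ell y)|^2
=\E_{y,y'}\E_\theta\prod_qY_q,
\end{equation}
where
$Y_q=\phi_q(\theta_q+(\ell y)_q)\overline{\phi_q(\theta_q+(\ell y')_q)}$.
For fixed $y,y'$, any $k$ of these variables are independent, and
$$\sum_q(1-|\E_\theta Y_q|^2)=D(y-y')^2\le4\lambda^2\le10^{-4}k.$$
Lemma \ref{prod} applies, and yields
$$\Big|\E_\theta\prod_qY_q\Big|\le e^{-D(y-y')^2/2}+O(e^{-k/4000}).$$
The inequality $D(y-y')\le\lambda/2$ means that $y\in y'+A'$, and by
(\ref{growth}) this has probability at most $2^{-m/2}$. Therefore the right
side of (\ref{vdc}) is at most
$2^{-m/2}+e^{-\lambda^2/8}+O(e^{-k/4000})$.\done

\section{Proof of Theorem \ref{t2}}

We compare the characteristic functions in a form which also allows for
heating.
\begin{proposition}\label{char}
There is an absolute constant $b\in(0,1/10]$ such that
$$\langle\exp(i\xi f_s^M)\rangle=\E\exp(i\xi G_s^M)+O(M^{-b})$$
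uniformly for $s\ge0$ and $|\xi|\le\min(M,1/s)^{2/3}$.
\end{proposition}

{\em Proof}. Put $\phi_q=\exp(i\xi g_{q,s}^M)$, so that
$\Phi=\prod\phi_q(\theta_q)=\exp(i\xi G_s^M)$. By (\ref{crude}),
Proposition \ref{sub} applies to $\Phi$. Since $k\asymp\log M$, it is enough
to show that the mean of $\Phi$ over a coset of a $k$-free subtorus differs
from its mean over $\T^N$ by $O(e^{-c'k})$, with an absolute $c'>0$. By
(\ref{C0}),
$$W=\sum_{q\le M}(1-|\E\phi_q|^2)\le C_0^2\sum_q\min(1,\xi^2a_q^2).$$
If $W\le10^{-4}k$, we apply Lemma \ref{prod}.

Suppose that $W>10^{-4}k$. Then $|\xi|$ is large, because $W\ll\xi^2$.
Lemma \ref{count} provides a set $J$ with $k\ll|J|\le k$ and
$$\eta\le|\xi|a_q\le1/(2C_0),\quad q\in J.$$
As $a_q\ll q^{-0.74}$, these indices satisfy
$q\le|\xi|^{3/2}\le\min(M,1/s)$. So the first harmonic of $g_{q,s}^M$ is
present and has amplitude at least $a_q/e$. The function
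$w(\theta)=\xi(g_{q,s}^M(\theta+y)-g_{q,s}^M(\theta))$ has mean zero, and
$|w|\le1$ by (\ref{C0}). Now (\ref{var}) and Bessel's inequality give
$$\chi(\phi_q,y)\ge\tfrac12\E w^2\ge(\eta/e)^2\sin^2(y/2),\quad q\in J.$$
Thus (\ref{nondeg}) holds with an absolute $\delta$. By Proposition \ref{bm},
the mean over the coset and the mean over $\T^N$ are both $O(e^{-c'k})$.\done

{\em Proof of Theorem \ref{t2}}. By Lemma \ref{trunc} and
Proposition \ref{char} with $s=0$, the function
$\varepsilon(\xi)=|\langle e^{i\xi f}\rangle-\E e^{i\xi G}|$ satisfies
$$\varepsilon(\xi)\ll\min(|\xi|,M^{-b})\quad\mbox{for}\quad
|\xi|\le\Xi:=M^{1/10}.$$
As $G$ has a bounded density, Esseen's smoothing inequality
\cite[XVI.3]{Feller} gives
\begin{equation}\label{disc}
\sup_v|\langle1_{\{f\le v\}}\rangle-\Pr(G\le v)|\ll\frac1\Xi+
\int_{-\Xi}^{\Xi}\frac{\varepsilon(\xi)}{|\xi|}\,d\xi\ll(\log H)^{-b/4}.
\end{equation}
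The substitution $t=\alpha\sqrt x$ maps $[X,X+U\sqrt X]$ onto an interval
$[T,T+H]$ with $(\log T)^6\le U\le H\le T$. We divide it into
$\lfloor\log H\rfloor$ equal parts. Estimate (\ref{disc}) applies to each
part, and on each part $dx/dt$ is constant up to a factor $1+O(1/\log H)$.
Summation over the parts proves the theorem.\done

\section{Heating the model}

In this section and the next, the level $v$ is fixed and implied constants
may depend on it.
\begin{lemma}\label{model}
For all sufficiently small $s>0$,
$$\E|G-v|-\E|G_s-v|\gg s^{1/2}/\log(1/s).$$
\end{lemma}

{\em Proof}. Let $\mathcal B$ be the set of primes $p\equiv1\pmod8$ with
$p\ge1/s$. Write $G=Y+Z$ and $G_s=Y_s+Z_s$, where $Y$ and $Y_s$ are the sums
over $q\in\mathcal B$. The pairs $(Y,Y_s)$ and $(Z,Z_s)$ are independent.
From (\ref{C0}), (\ref{four}) and orthogonality we have
\begin{equation}\label{Y}
\E Y^2\asymp\sum_{p\in\mathcal B}p^{-3/2}\asymp\frac{s^{1/2}}{\log(1/s)},
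\quad\E Y^4\ll(\E Y^2)^2,\quad\E Y_s^2\le e^{-2}\E Y^2.
\end{equation}

Let $\zeta_q$ be centered Gaussian variables of variance $2sq$, independent
of each other and of the $\theta_q$. Then $g_{q,s}(\theta_q)$ is the mean of
$g_q(\theta_q+\zeta_q)$ with respect to $\zeta_q$, and the family
$(\theta_q+\zeta_q)$ has the same distribution as $(\theta_q)$. By Jensen's
inequality, replacing $Y$ by $Y_s$, or $Z$ by $Z_s$, does not increase the
expectation of a convex function. In particular, if $\psi(y)=\E|Z+y-v|$, then
\begin{equation}\label{jen}
\E|G-v|=\E\psi(Y),\qquad\E|G_s-v|\le\E\psi(Y_s).
\end{equation}

As $s\to0$, we have $Z\to G$ in $L^2$. By Lemma \ref{dens} and dominated
convergence, the density $\rho_Z$ of $Z$ tends uniformly to that of $G$. So
for small $s$ we have $\rho_Z\ge c_0$ on $[v-1,v+1]$, where $c_0>0$ depends
only on $v$. Then
$$\psi''(y)=2\rho_Z(v-y)\ge2c_0(1-y^2)\quad\mbox{for all}\quad y\in\R,$$
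which means that $\psi(y)-c_0y^2+c_0y^4/6$ is convex. Applying Jensen's
inequality to this function, we get
$$\E\psi(Y)-\E\psi(Y_s)\ge c_0(\E Y^2-\E Y_s^2)-c_0\E Y^4/6.$$
In view of (\ref{Y}) and (\ref{jen}), this proves the lemma.\done

\section{Heating the error term}

We now show that a function with few sign changes loses little when heated.
The norms in this section are taken over the real line.
\begin{lemma}\label{loss}
Let $u=u_1+u_2$ be a real function with at most $n$ sign changes, where
$u_1\in L^1\cap L^4$ and $u_2\in L^1$. Then
$$\|u\|_1-\|K_s*u\|_1\le
2\int K_s(y)(n|y|)^{3/4}\|u_1(\cdot+y)-u_1\|_4\,dy+4\|u_2\|_1.$$
\end{lemma}

{\em Proof}. There is a step function $\sigma$ with values $\pm1$ and at most
$n$ jumps such that $\sigma u=|u|$ almost everywhere. Since
$\|K_s*u\|_1\ge\int\sigma\,(K_s*u)$, and $K_s$ is even with integral $1$,
$$\|u\|_1-\|K_s*u\|_1\le
\int K_s(y)\int(\sigma(t+y)-\sigma(t))\,u(t+y)\,dt\,dy.$$
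For fixed $y$, the inner integrand vanishes outside the set where
$\sigma(t+y)\ne\sigma(t)$, whose measure is at most $n|y|$. On this set it
equals $2|u(t+y)|\le2|u(t+y)-u(t)|$. We estimate the contribution of $u_1$ by
H\"older's inequality, and that of $u_2$ by the triangle inequality.\done

The increments of our function are almost as small as those of Brownian
motion.
\begin{lemma}\label{incr}
For all real $y$,
$$\langle(f_0^M(t+y)-f_0^M(t))^4\rangle\ll|y|^{9/5}+1/M.$$
\end{lemma}

{\em Proof}. Put $w_q=g_{q,0}^M(\theta_q+y\sqrt q)-g_{q,0}^M(\theta_q)$.
These functions have mean zero, and
$$|w_q|\le\sum_ma_{qm^2}\min(2,m\sqrt q\,|y|)
\ll|y|^{9/20}\sum_m(qm^2)^{-0.515}\ll|y|^{9/20}q^{-0.515}.$$
By (\ref{four}), the mean of $\Phi=(\sum w_q)^4$ over any coset of a $k$-free
subtorus is $O(|y|^{9/5})$. By (\ref{crude}), Proposition \ref{sub} applies
to $\Phi$.\done

{\em Completion of the proof of Theorem \ref{t1}}. Let $I=[T,T+H]$ be the
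image of $[X,X+U\sqrt X]$ under $t=\alpha\sqrt x$, so that $U\le H\le T$. We
have to estimate $n=V(I,f-v)$, which we may suppose finite. With $b$ from
Proposition \ref{char}, put
$$s=M^{-b/2},\qquad u=(f-v)1_I,\qquad u_1=(f_0^M-v)1_I,\qquad u_2=u-u_1.$$
Notice that $M^{-1/5}\le s$. So $\|u_2\|_1\ll Hs$ by Lemma \ref{trunc}.

First we estimate the loss from below. Let $s'$ be $0$ or $s$. By
Proposition \ref{char} and the boundedness of the second moments,
$$\langle\cos\xi(f_{s'}^M-v)\rangle-\E\cos\xi(G_{s'}^M-v)\ll\min(\xi^2,s^2),
\quad0\le\xi\le s^{-2/3}.$$
For larger $\xi$ the difference is at most $2$ in modulus. We insert these
bounds in the formula
$|y|=(2/\pi)\int_0^\infty(1-\cos\xi y)\xi^{-2}d\xi$, and use
Lemma \ref{trunc} to remove the truncation from the model. The result is
\begin{equation}\label{abs}
\langle|f_{s'}^M-v|\rangle=\E|G_{s'}-v|+O(s^{2/3}).
\end{equation}
Next,
$$(K_s*u_1)(t)-1_I(t)(f_s^M(t)-v)
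=\int K_s(y)(f_0^M(t-y)-v)(1_I(t-y)-1_I(t))\,dy,$$
and by (\ref{crude}) this function has $L^1$ norm $O(M)=O(Hs)$. Therefore
(\ref{abs}) and Lemma \ref{model} give
\begin{equation}\label{lower}
\frac{\|u\|_1-\|K_s*u\|_1}H=\E|G-v|-\E|G_s-v|+O(s^{2/3})
\gg\frac{s^{1/2}}{\log(1/s)}.
\end{equation}

Now we estimate the loss from above. The set of $t$ for which exactly one of
the points $t$, $t+y$ belongs to $I$ has measure at most $2|y|$. So
Lemma \ref{incr} and (\ref{crude}) imply
$$\|u_1(\cdot+y)-u_1\|_4^4\ll H\left(|y|^{9/5}+(1+|y|)/M\right).$$
As $\int K_s(y)|y|^a\,dy\asymp s^{a/2}$ for fixed $a\ge0$, Lemma \ref{loss}
gives
\begin{equation}\label{upper}
\frac{\|u\|_1-\|K_s*u\|_1}H\ll
\Big(\frac nH\Big)^{3/4}\left(s^{3/5}+s^{3/8}M^{-1/4}\right)+s
\ll\Big(\frac nH\Big)^{3/4}s^{3/5}+s.
\end{equation}

Comparison of (\ref{lower}) with (\ref{upper}) shows that
$(n/H)^{3/4}\gg s^{-1/10}/\log(1/s)$. For $X\ge X_0(v)$ we conclude that
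$$n\ge Hs^{-1/8}=HM^{b/16}\ge U(\log U)^{b/50}.$$
So Theorem \ref{t1} holds with $c=b/50$.\done

\section{The mean square of the zeta function}

Consider the error term
$$E(x)=\int_0^x|\zeta(\tfrac12+iy)|^2dy-x\log\frac x{2\pi}-(2\gamma-1)x.$$
\begin{theorem}
For $U=\sqrt X$, Theorems \ref{t1} and \ref{t2} hold with $R=E$, where
$$\alpha=\sqrt{8\pi},\qquad a_n=(2/\pi)^{1/4}d(n)n^{-3/4},\qquad
\beta_n=\pi n-\pi/4.$$
\end{theorem}

{\em Proof}. Put $\Delta^*(x)=-\Delta(x)+2\Delta(2x)-\Delta(4x)/2$. We use
two results of Jutila, see \cite{Jutila} and \cite[Ch. 15]{Ivic}. The
function $2\pi\Delta^*(x/2\pi)$ satisfies (\ref{vor}) with the parameters
above, and
$$\int_X^{2X}\left(E(x)-2\pi\Delta^*(x/2\pi)\right)^2dx\ll X^{4/3}(\log X)^3.$$
Hence Lemma \ref{trunc} holds for $f(t)=x^{-1/4}E(x)$ whenever
$H\gg T/\log T$. For $U=\sqrt X$ no shorter intervals occur in our proofs.
The function $f$ entered these proofs only through Lemma \ref{trunc}, the
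phases were arbitrary, and the $a_n$ differ from those of the divisor problem
by a constant factor.\done

\end{document}
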